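# The flow–cut gap grows exponentially with treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the worst multicommodity flow–cut gap on graphs of treewidth $k$, equivalently their worst $L_1$ distortion, lies between $2^{\Omega(k)}$ and $2^{O(k\log k)}$. The best previous lower bound was $\Omega(\log k)$, and the known finite upper bound was not explicit. We also show that $n$-vertex graphs excluding a fixed minor embed into $L_1$ with distortion $O((\log n\log\log n)^{1/3})$, improving Rao's $O(\sqrt{\log n})$.

## 1. Introduction

Graphs are finite and connected, with positive edge lengths and shortest-path metric $d$. An *$L_1$ pseudometric* is a nonnegative combination of cut pseudometrics. The *distortion* of a graph is the least $D$ such that some $L_1$ pseudometric $F$ satisfies $d\le F\le Dd$.

Let $C_k$ be the supremum of the distortion over graphs of treewidth at most $k$. By [GNRS, Theorem 3.2], $C_k$ is also their worst flow–cut gap, that is, the integrality gap of the standard linear program for Non-Uniform Sparsest Cut. Gupta, Newman, Rabinovich and Sinclair conjectured that the gap is bounded on every proper minor-closed family. Gupta, Talwar and Witmer [GTW] bypassed this conjecture for bounded treewidth by showing that a Sherali–Adams lift has gap $2$. They list progress on the conjecture itself as an open direction.

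**Previous results.**

- Expanders give $C_k=\Omega(\log k)$ [LLR]. To our knowledge no larger lower bound was known, even for $K_k$-minor-free graphs. For uniform demands and for multicut, the logarithm is the correct order [CF].
- $C_2=2$ [CJLV, LR]. Graphs of pathwidth $k$ have distortion $O(\sqrt k)$ [AFGN].
- OpenAI recently proved $C_k<\infty$ by a compactness argument that gives no estimate [O1]. They also proved constant distortion for planar and almost-embeddable graphs [O2].
- For general minor-free graphs the conjecture is open, and the best bound was $O(\sqrt{\log n})$ [Rao].

**Theorem 1.** Let $\kappa=(1+\sqrt3)/2$. For $k\ge7$,
$$\kappa^{\lfloor (k-1)/2\rfloor-2}\ \le\ C_k\ \le\ 2^{O(k\log k)}.$$
In particular, $C_k=\Omega(1.168^k)$.

Graphs of treewidth $k$ exclude $K_{k+2}$ as a minor. So the constant in the GNRS conjecture for $K_h$-minor-free graphs must be at least exponential in $h$, and the lift in [GTW] is exponentially stronger than the flow relaxation.

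**Theorem 2.** Every $n$-vertex $K_h$-minor-free graph has distortion, and hence flow–cut gap, $O_h\big((\log n\log\log n)^{1/3}\big)$.

The lower bound (Section 2) is self-contained. It nests many levels of the differentiation idea of Lee and Raghavendra [LR], at a cost of two vertices of width per level.

The upper bounds borrow from [O1] the particle system, its quadratic invariant, and the ideas of active scales and anchor lists. We reprove what we use. The new ingredients are Lemma 7 and a two-time test, which replace the Markov-flow theorem and the compactness argument used in [O1]. They allow bags of any size.

We do not settle the GNRS conjecture, and a factor $\log k$ remains in the exponent of Theorem 1.

## 2. The exponential lower bound

Fix $J\ge3$, put $k=2J+1$, and suppose $C_k\le D<\infty$. We show $D\ge\kappa^{J-2}$.

Call an $L_1$ metric $F$ *good* if $d\le F\le Dd$. On a graph of treewidth at most $k$, the good metrics form a nonempty compact set.

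**Lemma 3.** To each metric space $Q$ with at most $k+1$ points one can assign a nonempty compact set $\mathcal S(Q)$ of good metrics on $Q$ such that:

(a) the assignment commutes with isometries and with scaling;

(b) for nonempty $P\subseteq Q$, restriction maps $\mathcal S(Q)$ onto $\mathcal S(P)$.

*Proof.* A *host* of $Q$ is a graph that contains $Q$ isometrically and has a tree decomposition of width at most $k$ with $Q$ inside one bag. The complete graph on $Q$ is a host. For a host $G$, let $\mathcal S_G(Q)$ be the set of restrictions to $Q$ of good metrics on $G$. Put $\mathcal S(Q)=\bigcap_G\mathcal S_G(Q)$.

Gluing finitely many hosts along $Q$ gives a host that contains each of them isometrically. So the compact sets $\mathcal S_G(Q)$ have the finite intersection property, and $\mathcal S(Q)\neq\emptyset$. Part (a) is clear.

Gluing a host of $P$ to the complete graph on $Q$ along $P$ gives a host of $Q$. Hence restriction maps $\mathcal S(Q)$ into $\mathcal S(P)$. Conversely, let $F\in\mathcal S(P)$. Every host $G$ of $Q$ is a host of $P$, so $F$ has an extension in $\mathcal S_G(Q)$. These sets of extensions are compact and again have the finite intersection property. ∎

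We may therefore add and delete points freely, provided we never hold more than $2J+2$.

Work in $[-1,1]^J$ with the $\ell_\infty$ norm. Put $s_i=-e_i$, $t_i=e_i$ and $Q_j=\{s_1,t_1,\dots,s_j,t_j\}$. Choose $F^*\in\mathcal S(Q_J)$ that **lexicographically maximizes**
$$\big(F^*(s_1,t_1),\dots,F^*(s_J,t_J)\big)=:(2\lambda_1,\dots,2\lambda_J).$$
Then $1\le\lambda_j\le D$ for all $j$.

**Lemma 4.** Let $1\le j\le J$. Let $X\subseteq[-1,1]^J$ contain $Q_{j-1}$ and have at most $2J+2$ points. Let $F\in\mathcal S(X)$ satisfy $F(s_i,t_i)=2\lambda_i$ for all $i<j$. Let $a,b\in X$ have their first $j-1$ coordinates equal to zero.

(i) $F(a,b)\le\lambda_j\|a-b\|$.

(ii) Equality holds if, in addition, $s_j,t_j\in X$, $F(s_j,t_j)=2\lambda_j$, and $\|s_j-a\|+\|a-b\|+\|b-t_j\|=2$.

*Proof.* Part (ii) follows by applying (i) to the three segments and using the triangle inequality. We prove (i) by induction on $j$.

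Let $\|a-b\|=2\delta$ with $0<\delta\le1$. Restrict $F$ to $Q_{j-1}\cup\{a,b\}$. Both $a$ and $b$ are at distance $1$ from every point of $Q_{j-1}$. After an isometry of this set we may therefore assume $a=\delta s_j$ and $b=\delta t_j$.

If $\delta<1$, do the following for $i=j-1,\dots,1$ in turn. Extend $F$ to $\delta s_i,\delta t_i$ by Lemma 3. By (ii) at level $i$, we have $F(\delta s_i,\delta t_i)=2\delta\lambda_i$. Then delete $s_i,t_i$. At most $2j+2$ points are held at any time.

We end with an element of $\mathcal S(\delta Q_j)$. Rescale it by $1/\delta$ and extend it to $Q_J$. Its first $j-1$ entries are $2\lambda_1,\dots,2\lambda_{j-1}$, and its $j$th entry is $F(a,b)/\delta$. Maximality gives $F(a,b)/\delta\le2\lambda_j$. ∎

Now fix $j\le J-2$ and consider the five points
$$w=-e_{j+1},\qquad x=\tfrac12e_{j+2},\qquad y=-x,\qquad p=\tfrac12(s_j+w),\qquad q=\tfrac12(t_j+w).$$
Restrict $F^*$ to $Q_{j+2}$ and extend it to $x,y$. Lemma 4(ii) at levels $j+2$ and $j+1$ gives
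$$F(x,y)=\lambda_{j+2},\qquad F(w,x)=F(w,y)=\lambda_{j+1}.$$

Delete $s_{j+2},t_{j+2}$ and extend to $p,q$. For each $v\in\{w,x,y\}$, the sequence $s_j,p,v,q,t_j$ is a geodesic with four steps of length $\frac12$. Lemma 4(ii) at level $j$ gives
$$F(p,v)=F(v,q)=\lambda_j/2,\qquad F(p,q)=\lambda_j.$$

Every $L_1$ pseudometric satisfies the pentagonal inequality
$$F(w,x)+F(w,y)+F(x,y)+F(p,q)\le\sum_{v\in\{w,x,y\}}\big(F(p,v)+F(q,v)\big).$$
To check it, give weight $1$ to $w,x,y$ and weight $-1$ to $p,q$. For a cut with total weight $m$ on one side, the left side minus the right side equals $m(1-m)\le0$.

Substituting the values above yields
$$\lambda_j\ \ge\ \lambda_{j+1}+\tfrac12\lambda_{j+2}.$$
Since $\lambda_{J-1},\lambda_J\ge1$ and $\kappa^2=\kappa+\frac12$, we get $\lambda_j\ge\kappa^{J-1-j}$. Hence $D\ge\lambda_1\ge\kappa^{J-2}$. As $C_k$ is nondecreasing, this proves the lower bound in Theorem 1. ∎

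## 3. Cuts from particles

Let $G=(V,E)$ have a rooted tree decomposition with nonempty bags $X_t$. Let $B_t$ be the intersection of $X_t$ with its parent bag. At the root, let $B_t$ consist of one vertex of $X_t$. Each $B_t$ is nonempty and separates the bags in the subtree of $t$ from the other bags.

From now on, $k\ge2$ bounds the *adhesion*: $|B_t|\le k$. Scale $G$ to have diameter $1$, and put
$$N=k!+300k^4.$$

Both upper bounds rest on the following reduction, proved in Section 4.

**Theorem 5.** Suppose an $L_1$ pseudometric $F'$ on $V$ satisfies $F'\le d$ everywhere and $F'\ge d/D$ within every bag. Then $G$ has distortion at most $5N^{26}D$.

### Launches

We maintain $N$ functions $f_1,\dots,f_N:V\to\mathbb R$, called *particles*, initially zero. Each node $t$ inherits the list of its parent and then performs some launches.

A *launch* selects two particles that admit a common weakly increasing order on $B_t$. Let $\bar f$ be their average. It then draws a fresh random *noise* $\varphi:V\to\mathbb R$ vanishing on $B_t$, and replaces the two particles by $\bar f+\varphi$ and $\bar f-\varphi$.

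Some previously launched pairs will be *frozen*, which means they may not be selected. Pairs launched earlier at the same node are always frozen. We never freeze more than $8k^4$ pairs. So more than $k!$ particles remain available, and a launch is always possible.

**Lemma 6.** Fix $u,v\in V$. Let $e$ be the sum of $(|\varphi(u)-\varphi(v)|-d(u,v))_+$ over all launches so far on the path from the root. Then, for every $S\subseteq[N]$,
$$\sum_{i\in S}\big(f_i(u)-f_i(v)\big)\le|S|(N-|S|)\,d(u,v)+e.$$
In particular, if all noises are $1$-Lipschitz, all particles are $N$-Lipschitz.

*Proof.* A launch changes the sum only if $S$ contains exactly one selected index. The new sum is then the average of two old sums, over sets of sizes $|S|-1$ and $|S|+1$, plus at most $|\varphi(u)-\varphi(v)|$. The average of $s(N-s)$ over $s=|S|\pm1$ is $|S|(N-|S|)-1$. The claim follows by induction. ∎

### The random cut

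Fix all noises. Choose $H$ such that all particles are bounded in absolute value by $H-10N^2$.

For $g\in\{0,1\}$, a *$g$-interval* is an open interval $g/3+2^{-j}(l,l+1)$ with integers $j\ge0$ and $l$. Two $g$-intervals are nested or disjoint.

Every closed interval $I$ with $0<|I|\le\frac16$ lies in a $g$-interval of length at most $6|I|$, for some $g$. Indeed, choose $j$ with $2^{-j}/6\le|I|<2^{-j}/3$. The endpoints of the two grids at level $j$ are at least $2^{-j}/3$ apart, so $I$ misses those of one grid.

A *state* is a triple $(i,g,\theta)\in[N]\times\{0,1\}\times(-H,H)$. Give the states the measure $\nu$ that is half of Lebesgue measure for each $(i,g)$. A state labels a vertex $v$ by $\mathbf 1[\theta<f_i(v)]$.

Draw a state from normalized $\nu$ and pass it down the tree, with independent randomness in different branches. At node $t$ it changes as follows.

1. **At each launch involving its index,** replace it by a $\nu$-random state, among those with one of the two selected indices, that gives the same labels on $B_t$ under the new particles.
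2. **After the launches, stir.** Resample $\theta$ uniformly in the maximal $g$-interval that contains $\theta$ and lies in $(-H,H)\setminus f_i(B_t)$. Such an interval exists for almost every $\theta$.

Stirring is in the spirit of the diffusion used by Cheeger and Kleiner [CK].

Both operations preserve $\nu$. For the first, note that once the order on $B_t$ is fixed, the measure of thresholds giving any labelling of $B_t$ is an affine function of the particle.

Both operations also preserve the labels on $B_t$. So labelling $X_t$ by the final state at $t$ defines a cut of $V$ consistently. Let $F(u,v)$ be the probability that this cut separates $u$ and $v$, multiplied by the total mass of $\nu$. Then $F$ is an $L_1$ pseudometric, and for $u,v\in X_t$,
$$F(u,v)=\sum_i|f_i(u)-f_i(v)|,\tag{1}$$
where the $f_i$ are the final particles at $t$.

Every edge lies in a bag, so $F\le N^2d$ when all noises are $1$-Lipschitz. If a pair $\bar f\pm\varphi$ is still intact at $t$, then
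$$F(u,v)\ge2|\varphi(u)-\varphi(v)|\qquad(u,v\in X_t).\tag{2}$$
We write $\mathbb EF$ for the average over the noises. It is again an $L_1$ pseudometric.

## 4. Proof of Theorem 5

Put $K=N^3$, $M=2k^2+2$ and $\gamma=1/(32k^3)$. We choose launches with $1$-Lipschitz noises so that
$$\mathbb EF(x,y)\ge d(x,B_c)/K^8\tag{3}$$
whenever $x$ lies in a bag in the subtree of $c$ and $y$ lies in a bag outside it.

This suffices. Given $x,y$, let $t$ be the least common ancestor of two nodes whose bags contain them. By (3), both points are within $r=K^8\,\mathbb EF(x,y)$ of $X_t$. Hence
$$d(x,y)\le D\big(F'(x,y)+2r\big)+2r\le (DF'+4DK^8\,\mathbb EF)(x,y)\le5N^{26}D\,d(x,y).$$

To prove (3), attach to every node a leaf with bag $\{v\}$ for each vertex $v$ of its bag. Fix $c,x,y$. Number the nodes $1,\dots,z$ along a path from the root through $c$ to a leaf with $B_z=\{x\}$, and call these numbers *times*. Let $c$ have time $w\ge2$. Put $\rho_n=d(x,B_n)$, which is nonincreasing in $n$, and assume $r:=\rho_w>0$.

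### A separation test

**Lemma 7.** Fix $1$-Lipschitz noises. Let $w\le m\le n\le z$ and $0<\delta\le1$. Suppose particle $i$ equals $f$ at the end of time $m$ and takes part in no launch at times $m+1,\dots,n$. Suppose every $\theta$ with $|\theta-f(x)|\le3N^2\rho_n+\delta$ is at distance more than $\delta$ from at least one of the sets $f(B_m)$, $f(B_n)$. Then
$$F(x,y)\ge\frac{\delta}{24(k+1)}.$$

*Proof.* Let $n'\in[n,z]$ be the last time through which the particle is untouched. Let $a(\theta)$ be the probability that $x$ gets label $1$, given the final state $(i,g,\theta)$ at time $n'$.

If $n'=z$, then $a(\theta)=\mathbf 1[\theta<f(x)]$. Otherwise the next launch involving $i$ retains only the labels on $B_{n'+1}$. In both cases $a$ does not depend on $g$ and is a step function with at most $k+1$ pieces. For $p\in B_{n'}$ nearest to $x$,
$$\int\big|a(\theta)-\mathbf 1[\theta<f(p)]\big|\,d\theta\le F(x,p)\le N^2\rho_n.$$

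Put $\eta=\delta/(6(k+1))$, and call a piece *long* if its length is at least $\eta$. By the last display, within distance $2N^2\rho_n+(k+1)\eta$ of $f(p)$ we meet a long piece with $a\ge\frac12$ on the left, and a long piece with $a<\frac12$ on the right.

So in this range some long piece with $a\ge\frac12$ ends at a point $\theta^*$, and the next long piece has $a<\frac12$. The interval $I=[\theta^*-\eta,\theta^*+k\eta]$ then satisfies
$$\int_Ia\ge\eta/2,\qquad\int_I(1-a)\ge\eta/2.$$
Also $|\theta^*-f(x)|\le3N^2\rho_n+\delta$, because $f$ is $N$-Lipschitz.

For some $g$, the interval $I$ lies in a $g$-interval of length at most $\delta$. By hypothesis, that $g$-interval avoids $f(B_m)$ or $f(B_n)$. So at some time in $[m,n']$, a stirring interval for $(i,g)$ contains $I$. Let $I'$ be the largest such interval.

Every stirring interval for $(i,g)$ at these times that meets $I'$ is contained in $I'$. Consider a state $(i,g,\theta)$ with $\theta\in I'$, just before the stir at time $m$. Its threshold stays in $I'$, and is uniform on $I'$ at the end of time $n'$.

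Given such a state, $x$ therefore gets label $1$ with probability $\bar a$, the mean of $a$ on $I'$. It does so independently of the label of $y$, since $m\ge w$. These states have measure $|I'|/2$. Hence
$$F(x,y)\ge\tfrac12|I'|\min(\bar a,1-\bar a)\ge\eta/4.\qquad∎$$

### Anchors

At every node we perform one launch, called an *anchor* and named by its time $a$. With $A=B_a$, consider the functions
$$d(\cdot,A)\qquad\text{and}\qquad\big(2d(\cdot,A)-d(\cdot,u)\big)_+\quad(u\in A).$$
The noise is their sum with independent uniform coefficients in $[0,1/(4k)]$. It is $1$-Lipschitz and vanishes on $A$.

Say the anchor *resolves a pair by $\Delta>0$* if one of these functions differs by at least $\Delta$ on the pair. We use two facts.

**(A)** Suppose at most $2k^2$ given pairs $u,v$ are resolved by amounts $\Delta_{uv}$. With probability at least $\frac12$, the particle $f=\bar f+\varphi$ satisfies $|f(u)-f(v)|>\gamma\Delta_{uv}$ for all of them.

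Indeed, after conditioning on $\bar f$ and on all but the relevant coefficient, each pair fails with probability at most $8k\gamma$.

**(B)** If $R=d(x,A)>0$ and $d(q,x)\ge5R$, then $q,x$ is resolved by $R$.

If $d(q,A)\ge2R$, use $d(\cdot,A)$. Otherwise use the function belonging to a point $u\in A$ nearest to $x$. It equals $R$ at $x$ and $0$ at $q$.

Define lists of anchors as follows. Put $L_1=\{1\}$. For $n>1$, the list $L_n$ consists of $1$, $n$, and, for each $p,q\in B_n$ and $\mu\in\{\frac1{12},K^3\}$, the smallest $a\in L_{n-1}$ with
$$d(p,B_a)\le\mu\,d(p,q),$$
if one exists. Thus $|L_n|\le M$, and $L_n$ depends only on the path from the root to node $n$.

At time $n$, freeze the anchors in $L_{n-1}$, and also those in $L_{b-1}$ for every $b\in L_{n-1}\setminus\{1\}$. This freezes at most $M+M^2\le8k^4$ pairs. Anchors never re-enter the lists, so an anchor frozen at time $n$ has been frozen ever since its launch.

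Call anchor $a$ *young* if $a\ge w$, and *old* otherwise. Put $\sigma=r/K^5$. We show that, with probability at least $\frac12$, Lemma 7 applies with $\delta\ge\gamma\sigma/(6K^2)$. This gives $\mathbb EF(x,y)\ge\sigma/K^3$, which is (3).

### Case 1: a young anchor lasts long

Suppose that for some $n$, a young $a\in L_{n-1}$ has $\rho_a\ge\sigma/(2K^2)$ and $\rho_n\le\rho_a/K$.

This anchor resolves $x$ from every point of $B_a$ by $\rho_a$. Put $\delta=\gamma\rho_a/3$, and note that $3N^2\rho_n\le\delta$. On the event in (A), Lemma 7 applies with times $a$ and $n$.

### Case 2: there is no such anchor

Call a time $n>w$ a *pinch* if the smallest young anchor of $L_{n-1}$ is not in $L_n$.

*Pinches exist.* Let $\tau\in\{\sigma,\sigma/(2K)\}$, and let $n$ be the first time with $\rho_n\le\tau$. The smallest young $b\in L_{n-1}$ has $\rho_b>\tau$. Since Case 1 fails and $\rho_z=0$, this anchor leaves the lists at a pinch $e$ with $\tau/K<\rho_e\le\tau$.

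Let $e_1<\dots<e_s$ be all pinches from the one found for $\sigma$ to the one found for $\sigma/(2K)$. At these times $\sigma/(2K^2)<\rho\le\sigma$, and $\rho_{e_1}-\rho_{e_s}\ge\sigma/(2K)$.

*One old anchor spans two distant pinches.* Let $\alpha(n)$ be the largest old anchor in $L_{n-1}$. For $n\ge w$, it is nonincreasing and takes at most $M$ values. Group the gaps $(e_i,e_{i+1})$ by the value of $\alpha(e_i)$. Some group, with value $a$, runs from a pinch $m$ to a pinch $n$ with
$$\rho_m-\rho_n\ge\Delta:=\sigma/(2KM).$$

Let $(e,n)$ be its last gap, and let $b\le e$ be the smallest young anchor in $L_e$. No pinch lies strictly between $e$ and $n$, so $b\in L_{n-1}$. Since $a\in L_{e-1}$ and $a<b\le e$, we also have $a\in L_{b-1}$. Thus $a$ is frozen through time $n$. Put $R=\rho_a\ge r$.

*The separators at the two pinches.* Let $l\in\{m,n\}$, and let $p\in B_l$ be nearest to $x$. The smallest young anchor $b'$ of $L_{l-1}$ has $\rho_{b'}<K\sigma$, because Case 1 fails. So $d(p,B_{b'})\le2K\sigma$. Every smaller anchor $a'\in L_{l-1}$ satisfies $a'\le a$, so $d(p,B_{a'})\ge R-\sigma\ge R/2$.

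Since $b'$ was not kept, no value $\mu\,d(p,q)$ with $q\in B_l$ lies in $[2K\sigma,R/2)$. The two values of $\mu$ exclude overlapping ranges of $d(p,q)$, since $R\ge K^5\sigma$. Therefore every $q\in B_l$ is either

- *near*, with $d(p,q)<\varepsilon:=2\sigma/K^2\le\Delta/8$, or
- *far*, with $d(p,q)\ge6R$.

By (B), anchor $a$ resolves every far point from $x$ by $R$.

A shortest path from $B_a$ to $x$ meets $B_l$ in a point $v$. This point is within $R$ of $x$, so it is near. It satisfies $d(v,B_a)=R-d(v,x)$. Hence every near $q\in B_l$ has
$$|d(q,B_a)-(R-\rho_l)|\le3\varepsilon.$$
So anchor $a$ resolves each near point of $B_m$ from each near point of $B_n$ by $\Delta-6\varepsilon\ge\Delta/4$.

Apply (A) to these at most $k^2+2k$ pairs, and put $\delta=\gamma\Delta/8$. On the resulting event, no $\theta$ is within $\delta$ of the $f$-values of near points in both $B_m$ and $B_n$. Also, no $\theta$ within $3N^2\sigma+\delta$ of $f(x)$ is within $\delta$ of the value of a far point, since $\gamma R\ge3N^2\sigma+2\delta$.

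Thus Lemma 7 applies with times $m$ and $n$. This proves (3) and Theorem 5. ∎

## 5. The upper bound in Theorem 1

We use the padded decomposition theorem [KPR, FT]. If $G$ is $K_h$-minor-free, there is $\beta=O(h^2)$, $\beta\ge2$, with the following property. For every $\Delta>0$ there is a random partition of $V$ into parts of diameter less than $\Delta$, such that any given ball of radius $\Delta/\beta$ lies inside one part with probability at least $\frac12$.

Suppose we are given sets $Y_t\supseteq B_t$ of size at most $k$. Call an integer $j$ *active at $t$* if two points of $Y_t$ are at a distance in $[2^{j-1},2^{j+2}]$. At most $2k^2$ integers are active at each node. A pair $u,v$ has *scale $j$* if $2^j\le d(u,v)<2^{j+1}$. The triangle inequality gives:

**(C)** If $u,v$ has scale $j$ and no two points of a set $B$ are at a distance in $[2^{j-1},2^{j+2}]$, then $u$ or $v$ is at distance at least $d(u,v)/8$ from $B$.

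**Lemma 8.** There is an $L_1$ pseudometric $F_0\le N^2d$ with the following property. Suppose $u,v\in X_t$ has scale $j$, and $j$ is active at $t$. Let $c$ be the highest ancestor of $t$ such that $j$ is active along the whole path from $c$ to $t$. Then
$$F_0(u,v)\ge\tfrac14\min\{d(u,B_c),\ d(u,v)/(4\beta)\}.$$

*Proof.* Run a new particle process. Whenever $j$ becomes active at a node $c$, take a padded partition with $\Delta=2^{j-1}$ and independent fair bits $\xi_P$ for its parts. Writing $P(v)$ for the part containing $v$, launch the $1$-Lipschitz noise
$$\varphi(v)=\min\{d(v,B_c),\ \xi_{P(v)}\,d(v,V\setminus P(v))\}.$$
Freeze the pair for as long as $j$ stays active.

The given $u,v$ lie in different parts. With probability at least $\frac18$, we have $\varphi(v)=0$ and $\varphi(u)\ge\min\{d(u,B_c),2^{j-1}/\beta\}$. Apply (2) and take $F_0=\mathbb EF$. ∎

Now let $G$ have treewidth at most $k-1$, and take $Y_t=X_t$. Here $\beta=O(k^2)$. The scale of every pair in $X_t$ is active at $t$. The set $B_c$ in Lemma 8 is a single vertex or lies in a bag where $j$ is inactive. So (C) gives $F_0\ge d/(16\beta)$ within every bag.

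Theorem 5 with $F'=F_0/N^2$ yields
$$C_{k-1}\le80\beta N^{28}=2^{O(k\log k)}.\qquad∎$$

## 6. Proof of Theorem 2

Here $n=|V|$ is large, and all implicit constants depend only on $h$. Besides padded decompositions, we use three known facts about a $K_h$-minor-free graph $G$.

**(F1)** $G$ has a tree decomposition with at most $n$ nodes and adhesion $O(1)$, in which every bag, with the metric $d$, has $L_1$ distortion $O(1)$. Indeed, the structure theorem [RS] gives almost-embeddable torsos. Weighting their edges by $d$ realizes the bag metrics, and such graphs have bounded distortion [O2].

**(F2)** Every $1$-Lipschitz map from a subset of $V$ to a Banach space has an $O(1)$-Lipschitz extension to $V$ [LN].

**(F3)** For every $Z\subseteq V$ there are $O(\log(2|Z|))$ real $1$-Lipschitz functions $\psi_i$ on $V$ such that $\max_i|\psi_i(u)-\psi_i(v)|\gtrsim d(u,v)$ for all $u,v\in Z$. This follows because some weighted minor of $G$ on $Z$ preserves distances up to a constant [CCL+], and that minor embeds into $\ell_\infty^{O(\log(2|Z|))}$ with constant distortion [KLMN].

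### Balancing

As in [GTW], we first reduce the depth to $O(\log n)$. Consider a subtree with at most three boundary edges, starting with the whole tree. If it has exactly three, choose the median $t$ of their endpoints in the subtree. Otherwise choose a centroid $t$. Form a bag from $X_t$ and the adhesion sets of the boundary edges, and recurse on the components left by deleting $t$.

Components again have at most three boundary edges, and their sizes halve every two levels. The new adhesion is $k=O(1)$. Each bag gains $O(1)$ points, which changes its distortion by a constant factor: send each new point to a nearest old point and give it one extra coordinate.

Fix a parameter $2\le m\le n$. Call a child of $t$ *heavy* if its subtree has at least a $1/m$ fraction of the nodes in the subtree of $t$, and *light* otherwise. Let $Z_t$ be the union of $B_t$ and the sets $B_c$ over heavy children $c$. Then $|Z_t|=O(m)$.

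Take $Y_t=B_t$, and let $F_0$ be given by Lemma 8. We construct two more pseudometrics.

### Pairs far from $Z_t$

We claim there is an $O(1)$-Lipschitz map $\Phi_t:X_t\to L_1$ that vanishes on $Z_t$ and satisfies
$$\|\Phi_t(u)-\Phi_t(v)\|\gtrsim\min\{d(u,v),d(u,Z_t)\}\qquad(u,v\in X_t).\tag{4}$$

Let $\Gamma$ be a noncontracting $O(1)$-Lipschitz embedding of $X_t$ into $L_1$. Fix a Lipschitz function $\tau:\mathbb R\to[0,1]$ equal to $1$ on $[\frac12,4]$ and to $0$ outside $[\frac14,8]$. For every integer $i$ and $\eta\in\{1,1/(2\beta)\}$, take a padded partition with $\Delta=\eta2^i$. For each part $P$ meeting $X_t$, choose $v_P\in P\cap X_t$ and form the block
$$v\mapsto\chi(v)\,\big(\Gamma(v)-\Gamma(v_P),\,2^i\big),\qquad
\chi(v)=\tau\!\left(\frac{d(v,Z_t)}{2^i}\right)\min\left\{1,\frac{2\beta\,d(v,V\setminus P)}{\eta2^i}\right\}.$$
Each block is $O(1)$-Lipschitz, and only $O(1)$ blocks are nonzero at any point. Let $\Phi_t$ be their direct sum, taken also over the outcomes of the partitions with their probabilities as weights.

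Suppose $2^i\le d(u,Z_t)<2^{i+1}$. If $d(u,v)\le2^i/(2\beta)$, then with probability at least $\frac12$ a block with $\eta=1$ has $\chi(u)=\chi(v)=1$. Otherwise, with probability at least $\frac12$ a block with $\eta=1/(2\beta)$ has $\chi(u)=1$ and $\chi(v)=0$. This proves (4).

Set $\Phi_t=0$ on all bags outside the subtree of $t$, and on all bags in subtrees of heavy children. The map stays $O(1)$-Lipschitz because $Z_t$ separates these bags from $X_t$. Extend it to $V$ by (F2), and put
$$F_1(u,v)=\sum_t\|\Phi_t(u)-\Phi_t(v)\|.$$

The map $\Phi_t$ vanishes on $X_s$ unless $s=t$ or $s$ lies in the subtree of a light child of $t$. For fixed $s$, there are at most $T=1+\log n/\log m$ such nodes $t$. Hence $F_1\lesssim Td$ on edges, and therefore everywhere.

### Pairs near $Z_t$

Take the functions $\psi_i$ from (F3) for $Z_t$. Let $\mathcal G_t$ consist of $d(\cdot,B_t)$ and the functions $(\psi_i-\psi_i(b))/100$, for $b\in B_t$, truncated to lie between $\pm d(\cdot,B_t)$. These $O(\log m)$ functions are $1$-Lipschitz and vanish on $B_t$. Moreover,
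$$\max_{g\in\mathcal G_t}|g(u)-g(v)|\gtrsim d(u,v)\quad\text{if }u,v\in Z_t\text{ and }d(u,B_t)\ge d(u,v)/16.\tag{5}$$
If $d(v,B_t)\le d(u,B_t)/2$, use the distance function. Otherwise take $b$ nearest to $u$; then no truncation occurs at $u$ or $v$.

Run a particle process that launches, at each node $t$, the noise
$$\varphi_t=\varepsilon\sum_{g\in\mathcal G_t}\pm g$$
with independent signs. Here $\varepsilon$ is a small constant times $(\log m\log\log n)^{-1/2}$.

Freeze the pair launched at $s$ at a descendant $t$ if some $j$ is inactive at $s$ and active at every later node on the path to $t$. Each integer active at $t$ accounts for one such $s$. So at most $2k^2$ pairs are frozen, and each has been frozen since its launch.

By Hoeffding's inequality,
$$\mathbb E\big(|\varphi_t(u)-\varphi_t(v)|-d(u,v)\big)_+\lesssim d(u,v)/\log n.$$
The depth is $O(\log n)$, so Lemma 6 and (1) show that $F_2=\mathbb EF$ satisfies $F_2\lesssim d$. If the pair launched at $s$ is intact at $t$, then (2) and Jensen's inequality give
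$$F_2(u,v)\ge\varepsilon\max_{g\in\mathcal G_s}|g(u)-g(v)|\qquad(u,v\in X_t).\tag{6}$$

### Conclusion

Let $u,v\in X_t$ have scale $j$ and distance $r$. Let $s$ be the lowest ancestor of $t$, possibly $t$ itself, at which $j$ is inactive. It exists because nothing is active at the root. By (C), one of $u,v$ is at distance at least $r/8$ from $B_s$.

Choose a small constant $c_2$, and then a much smaller constant $c_1$. At least one of the following cases holds.

- **One of $u,v$ is at distance at least $c_1r$ from $X_s$.** Then $s\ne t$. The node $c$ in Lemma 8 is a child of $s$, so $B_c\subseteq X_s$. Hence $F_0(u,v)\gtrsim r$.
- **Both are within $c_1r$ of $X_s$, and one is at distance at least $c_2r$ from $Z_s$.** Apply (4) to their nearest points in $X_s$. Since $\Phi_s$ is $O(1)$-Lipschitz, $F_1(u,v)\gtrsim r$.
- **Both are within $c_2r$ of $Z_s$.** Apply (5) to their nearest points in $Z_s$. Since the functions in $\mathcal G_s$ are $1$-Lipschitz, (6) gives $F_2(u,v)\gtrsim\varepsilon r$.

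A constant multiple of $F_0+F_1/T+F_2$ therefore satisfies the hypothesis of Theorem 5 with
$$D=O\!\left(\frac{\log n}{\log m}+\sqrt{\log m\,\log\log n}\right).$$
Taking $\log m=(\log n)^{2/3}(\log\log n)^{-1/3}$ proves Theorem 2. ∎
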